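\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\title[Residual nilpotence of random groups]{Random groups of deficiency at least two are residually torsion-free nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nc}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\aas}{a.a.s.\ }

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
The random nilpotent groups of Cordes, Duchin, Duong, Ho and S\'anchez are the lower central quotients of a random group $\Gamma=F_m/\nc R$. We show that when $|R|\le m-2$ these quotients detect every nontrivial element of $\Gamma$: asymptotically almost surely, $\Gamma$ embeds in a free pro-$p$ group of rank $m-|R|$. Hence $\Gamma$ is residually torsion-free nilpotent, residually a finite $p$-group for every prime $p$, and bi-orderable. These properties were previously known only for a subgroup of finite index. The bound on $|R|$ is sharp.

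We deduce that Baumslag's parafree groups are typical. A random group of deficiency $d\ge2$ is parafree, and not free, with limiting probability $1/(\zeta(d+1)\cdots\zeta(m))$, which always exceeds $71\%$. In particular, almost every one-relator group on $m\ge3$ generators is residually torsion-free nilpotent, and a proportion $1/\zeta(m)$ of them are parafree.

The main step is to prove that the multivariable Alexander polynomial of a random group of deficiency at least two is trivial.
\end{abstract}

\maketitle

\section{Introduction and background}

\subsection{Random groups and their nilpotent quotients}

Fix $m\ge2$ and $r\ge1$, and let $F_m$ be free on $a_1,\dots,a_m$. Choose relators $R=(w_1,\dots,w_r)$ independently, by giving each the length $\ell$ or $\ell-1$ with equal probability and then taking a uniform freely reduced word of that length. Then $\Gamma=F_m/\nc R$ is a random group in the \emph{few-relator model}, and $d=m-r$ is the \emph{deficiency} of its presentation. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$.

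Cordes, Duchin, Duong, Ho and S\'anchez \cite{CDDHS} defined a \emph{random nilpotent group} by imposing the same relators on the free nilpotent group $N_{s,m}$ of step $s$ and rank $m$. If $\Gamma=\Gamma_1\ge\Gamma_2\ge\cdots$ is the lower central series, then
$$N_{s,m}/\nc R\cong\Gamma/\Gamma_{s+1},$$
and they used this to transfer information back to $\Gamma$. They determined when the nilpotent quotients see nothing: $\Gamma$ is \aas perfect exactly when the number of relators tends to infinity. We determine when the nilpotent quotients see everything. Recall that a group is \emph{residually} in a given class if each nontrivial element survives in some quotient from that class.

\begin{theorem}[Residual nilpotence of random groups]\label{main}
Suppose $r\le m-2$, and let $T$ be the torsion subgroup of the abelianization of $\Gamma$. Then \aas $\Gamma$ embeds in the free pro-$p$ group of rank $m-r$ for every prime $p$ not dividing $|T|$. In particular, $\Gamma$ is \aas residually torsion-free nilpotent.

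If $r\ge m-1$, then \aas $\Gamma$ is not residually torsion-free nilpotent, and for large $\ell$ its probability of being residually nilpotent is bounded away from $1$.
\end{theorem}

Following Baumslag \cite{Ba67}, a group $\Gamma$ is \emph{parafree} of rank $d$ if it is residually nilpotent and $\Gamma/\Gamma_{s+1}\cong N_{s,d}$ for all $s$. The standard non-free examples come from relators of a special shape, or from splittings over cyclic subgroups \cite{Ba67,Ba94,JM}. It turns out that most presentations of deficiency at least two give examples.

\begin{theorem}[Probability of being parafree]\label{parafree}
If $d=m-r\ge2$, then
$$\Pr(\Gamma\text{ is parafree and not free})\longrightarrow\frac{1}{\zeta(d+1)\,\zeta(d+2)\cdots\zeta(m)}.$$
\end{theorem}

Residual properties of random groups have been studied by several methods. Sapir and \v Spakulov\'a \cite{SS} proved that a random one-relator group on at least three generators is residually finite, and virtually residually $p$ for all large $p$. Since random presentations have small cancellation, the theorems of Wise \cite{Wi}, Haglund--Wise \cite{HW} and Agol \cite{Ag} embed a finite-index subgroup of $\Gamma$ in a right-angled Artin group, which is residually torsion-free nilpotent. That argument works for every $r$, including values for which $\Gamma$ is usually perfect, so it cannot decide whether $\Gamma$ itself is residually nilpotent. Kielak, Kropholler and Wilkes \cite{KKW} proved that for $r\le m-2$ the group $\Gamma$ \aas embeds in a virtually free-by-cyclic group, and its first $\ell^2$-Betti number is now known for all $r$ \cite{DS}. On the nilpotent side, Garreta, Miasnikov and Ovchinnikov \cite{GMO} showed that $\Gamma/\Gamma_{s+1}$ is generically virtually free nilpotent when $r\le m-2$. This describes the individual quotients but not the intersection of their kernels.

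No characterization of residual nilpotence is available to apply, even for one relator. Finding one is Problem 2.7.5 in the survey \cite{LN}; see \cite{CGW} for sufficient conditions and \cite{Li} for the rationally solvable analogue. Theorems~\ref{main} and~\ref{parafree} settle the generic case for $m\ge3$.

Our starting point is a theorem of Baumslag \cite[Thm 6]{Ba94}: if a finitely generated group $G$ has a free normal subgroup $N$ with $G/N\cong\Z$, and $G/[N,N]$ is residually torsion-free nilpotent, then so is $G$. We use a version with $\Z^d$ in place of $\Z$. It requires a free kernel, which we obtain by adapting \cite{SS,KKW}. It also requires that the maximal minors of the Alexander matrix have no common factor, and proving this is the new part of the argument. The difficulty is that the entries of a row all come from the same word, and even the ring containing them depends on $R$. We exhibit local moves on the relators which fix the ring and make the entries independent, once one column is discarded. One minor then leaves only polynomially many candidates for a common factor, and each candidate survives one further column with superpolynomially small probability. The discarded column and the further column account for the hypothesis $d\ge2$.

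The paper is organized as follows.
\begin{itemize}
\item The rest of this section fixes notation and proves the embedding criterion, along with a lemma on random matrices over unique factorization domains.
\item We introduce moves on four-letter blocks of a random word, and use them to study its path in $\Z^m$ and the torsion in the abelianization. (\S\ref{sec-walk})
\item We prove that the Alexander polynomial is \aas trivial. (\S\ref{sec-alex})
\item We prove that $\Gamma$ \aas maps onto $\Z$ with free kernel. (\S\ref{sec-peaks})
\item We deduce the first part of Theorem~\ref{main} and Theorem~\ref{parafree}. We also show that $\Gamma$ is bi-orderable and that all its proper quotients have smaller deficiency. (\S\ref{sec-main})
\item We prove sharpness, and find the distribution of the step of a random nilpotent group whenever $r<m$. (\S\ref{sec-sharp})
\end{itemize}

\subsection{Weights and Fox derivatives}

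The \emph{weight vector} $\A(w)\in\Z^m$ of a word $w$ lists its exponent sums, and we put $e_j=\A(a_j)$. Let $W$ be the $r\times m$ matrix with rows $\A(w_i)$. We say that $R$ has \emph{full rank} if $W$ has rank $r$. Write
$$H=\ab(\Gamma)/T,\qquad K=\ker(\Gamma\to H).$$
If $R$ has full rank, then $H\cong\Z^d$, and a prime $p$ divides $|T|$ exactly when $W$ has rank less than $r$ modulo $p$.

Let $z_j$ be the image of $a_j$ in $H$, written multiplicatively, and let $z^x=z_1^{x_1}\cdots z_m^{x_m}$ for $x\in\Z^m$. The \emph{Fox derivatives} $\partial_j:F_m\to\Z[H]$ are determined by
$$\partial_j a_j=1,\qquad \partial_ja_n=0\quad(n\ne j),\qquad \partial_j(uv)=\partial_ju+z^{\A(u)}\partial_jv .$$
The \emph{Alexander matrix} is the $r\times m$ matrix $J=(\partial_jw_i)$. It is the boundary map from $2$-chains to $1$-chains in the cover of the presentation complex with deck group $H$. So, if
$$M=\Z[H]^m/\Z[H]^rJ,$$
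then $g\mapsto\bigl((\partial_1g,\dots,\partial_mg),z^{\A(g)}\bigr)$ defines a homomorphism $\Gamma\to M\rtimes H$ whose restriction to $K$ induces an injection $\ab(K)\hookrightarrow M$.

When $R$ has full rank, $\Q[H]$ is a Laurent polynomial ring in $d$ variables, and hence a unique factorization domain. The \emph{Alexander polynomial} $\Delta$ is the greatest common divisor in $\Q[H]$ of the $r\times r$ minors of $J$. It is defined up to units, and it is nonzero because $J$ specializes to $W$ when all $z_j=1$.

For a prime element $f$ of a domain $\Lambda$, we write $\kappa(f)$ for the fraction field of $\Lambda/(f)$. The \emph{rank modulo $f$} of a matrix is its rank over $\kappa(f)$. Thus $\Delta=1$ if and only if $J$ has rank $r$ modulo every prime of $\Q[H]$.

\begin{remark}[Comparison of models]\label{models}
With probability bounded away from zero, all relators are cyclically reduced of length $\ell$. So our \aas statements also hold in the model of \cite{KKW}.

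In the other direction, cyclic reduction shortens a random reduced word by an amount that is bounded in probability, and the result is uniform given its length. Tuples with prescribed lengths within a constant of $\ell$ form a positive proportion of all tuples of cyclically reduced words of length at most $\ell$. So generic properties in the model of Arzhantseva--Ol'shanskii hold \aas in ours. In particular, $\Gamma$ is \aas a torsion-free, one-ended hyperbolic group \cite{AO,KS}. We will only use that it is neither free nor abelian.
\end{remark}

\subsection{An embedding criterion and a linear algebra lemma}

Write $\widehat G$ for the pro-$p$ completion of a group $G$. We use the following standard facts (see \cite{RZ,MKS}). Closed subgroups of free pro-$p$ groups are free pro-$p$. A continuous surjection between free pro-$p$ groups of the same finite rank is an isomorphism. The groups $F_k$ and $N_{s,k}$ embed in their pro-$p$ completions. Finally, $\widehat F_k$ is the inverse limit of the torsion-free nilpotent groups $\widehat N_{s,k}$.

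If the weight vectors of the relators in a finite presentation of deficiency $d$ are independent modulo $p$, then the relators are part of a basis of the free pro-$p$ group on the generators. Hence the presented group has pro-$p$ completion $\widehat F_d$.

The next statement is a multivariable form of Baumslag's theorem. The idea of recognizing parafree groups by embedding them in free pro-$p$ groups is used in \cite{JM,Mo}.

\begin{proposition}[Embedding criterion]\label{criterion}
Suppose that $R$ has full rank, that $K$ is a free group, and that $\Delta=1$. Then for every prime $p\nmid|T|$, the map $\Gamma\to\widehat\Gamma\cong\widehat F_d$ is injective.
\end{proposition}

\begin{proof}
We first check that $M\otimes\Q$ is a torsion-free $\Q[H]$-module. Suppose $fv=uJ$, where $f$ is prime, $v\in\Q[H]^m$ and $u\in\Q[H]^r$. Since $J$ has rank $r$ modulo $f$, we have $u=fu'$ for some $u'$, and so $v=u'J$. Thus every prime, and hence every nonzero element, acts injectively on $M\otimes\Q$.

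Being finitely generated and torsion-free of rank $d$, this module embeds in $\Q[H]^d$. Clearing denominators gives a $\Z[H]$-linear map $\theta:M\to\Z[H]^d$ whose kernel is the $\Z$-torsion of $M$. Since $\ab(K)$ is free abelian, $\theta$ is injective on $\ab(K)$.

Let $\Omega=\Z_p[[\widehat H]]$ be the completed group ring. It is a power series ring in $d$ variables over $\Z_p$, and it contains $\Z_p[H]$. The composite
$$\Gamma\longrightarrow M\rtimes H\longrightarrow\Z[H]^d\rtimes H\longrightarrow\Omega^d\rtimes\widehat H$$
takes values in a pro-$p$ group, so it factors through a continuous homomorphism $\rho$ on $\widehat\Gamma$.

Now let $1\ne g\in\Gamma$. If $g\notin K$, then $g$ survives in $\widehat H$. Otherwise $g$ is a nontrivial word in finitely many members $x_1,\dots,x_k$ of a free basis of $K$. Let $P$ be the closed subgroup of $\widehat\Gamma$ generated by their images. In $\Z[H]^d$ the images of the $x_i$ are independent over $\Z$, so in $\Z_p[H]^d\subset\Omega^d$ they are independent over $\Z_p$. Hence $\rho(P)\cong\Z_p^k$, and the free pro-$p$ group $P$ has rank exactly $k$. The surjection $\widehat F_k\to P$ given by the $x_i$ is therefore an isomorphism, and $g$ survives in $P$.
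\end{proof}

We will apply the following lemma over both $\Z$ and $\Q[H]$. Using one polynomial to limit the set of primes that need to be tested is familiar from the Ekedahl--Poonen sieve \cite{Po}.

\begin{lemma}[Full rank modulo many primes at once]\label{sieve}
Let $\cP$ be a set of pairwise non-associate primes in a unique factorization domain $\Lambda$. Let $B$ be a random $r\times(r+1)$ matrix over $\Lambda$ with independent entries, each taking finitely many values. Suppose that
\begin{enumerate}
\item for each $f\in\cP$, each entry lies in any given class modulo $f$ with probability at most $\epsilon$;
\item every nonzero minor of $B$ is always divisible by at most $D$ members of $\cP$.
\end{enumerate}
Then with probability at least $1-r(D+1)\epsilon$, the matrix $B$ has rank $r$ modulo every $f\in\cP$.
\end{lemma}

\begin{proof}
We may assume $\cP\ne\emptyset$, so that no entry takes any single value with probability greater than $\epsilon$. Let $\delta_k$ be the upper left $k\times k$ minor, with $\delta_0=1$. Let $E_k$ be the event that $\delta_k\ne0$ and that the upper left $k\times(k+1)$ submatrix has rank $k$ modulo every $f\in\cP$. The event $E_0$ is certain, so it is enough to show that $\Pr(E_{k-1}\setminus E_k)\le(D+1)\epsilon$.

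The minor $\delta_k$ is $B_{kk}\delta_{k-1}$ plus terms not involving $B_{kk}$. Hence $\Pr(\delta_{k-1}\ne0,\ \delta_k=0)\le\epsilon$.

Next, condition on the first $k$ columns. They determine $E_{k-1}$ and $\delta_k$; suppose that $E_{k-1}$ holds and $\delta_k\neq0$. Then $E_k$ can fail only at one of the at most $D$ primes $f\in\cP$ dividing $\delta_k$. Modulo such an $f$, the upper left $k\times k$ submatrix has rank exactly $k-1$, by $E_{k-1}$. Its rows therefore satisfy a nontrivial relation over $\kappa(f)$, with coefficients $c_1,\dots,c_k$ that are unique up to scaling. Failure at $f$ requires $\sum_i c_iB_{i,k+1}=0$ in $\kappa(f)$, and this has probability at most $\epsilon$.
\end{proof}

\section{Random walk and block moves}\label{sec-walk}

A random relator traces a non-backtracking walk in $\Z^m$. Cut each relator, starting from the left, into \emph{blocks} of four letters, with at most three letters left over. The \emph{position} of a block is the weight vector of the prefix preceding it.

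Let $S$ be a set of reduced words of length four, all with the same first letter and all with the same last letter. Replacing a block from $S$ by another member of $S$ keeps the relator reduced. Suppose we condition on the lengths of the relators, on which blocks belong to $S$, and on all letters outside those blocks. Then these blocks are independent and uniform in $S$. We call this \emph{resampling} the blocks in $S$. Several disjoint sets can be resampled simultaneously.

We mainly use two kinds of blocks.
\begin{itemize}
\item For $1\le n\le m$, an \emph{$n$-dial} is a block equal to $a_{n+1}a_n^{2}a_{n+1}$ or $a_{n+1}a_n^{-2}a_{n+1}$, with indices modulo $m$. Changing it translates the rest of the walk by $\pm4e_n$.
\item For $1\le j<m$, a \emph{$j$-switch} is a block equal to $a_ja_ja_ma_j$ or $a_ja_ma_ja_j$. Changing it does not move the rest of the walk.
\end{itemize}
These $2m-1$ pairs of words are disjoint.

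Put $L=\lfloor\ell^{1/10}\rfloor$, and divide the blocks of each relator as evenly as possible into $4L$ consecutive \emph{stretches}. Throughout, $\ell$ is large and implied constants depend only on $m$ and $r$.

\begin{lemma}[Blocks are plentiful]\label{plenty}
With probability $1-O(e^{-\sqrt\ell})$, every reduced word of length four occurs at least $\ell^{4/5}$ times as a block in every stretch of every relator.
\end{lemma}

\begin{proof}
Given all letters preceding two consecutive blocks, the second block equals a prescribed reduced word with probability at least $(2m)^{-8}$. Each stretch contains on the order of $\ell^{9/10}$ disjoint pairs of consecutive blocks. The claim follows from the Chernoff bound for a binomial variable and a union bound.
\end{proof}

If $S_k$ is a sum of $k$ independent uniform signs, then for every $y$ and every odd prime $p$,
\begin{equation}\label{binomial}
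\Pr(S_k=y)\le k^{-1/2},\qquad \Pr(S_k\equiv y \bmod p)\le \frac1p+k^{-1/2}.
\end{equation}
The first bound is standard. For the second, the superlevel sets of the binomial distribution are intervals, and an interval meets any two residue classes in sets whose sizes differ by at most one. So the probabilities of two classes differ by at most the largest atom.

\begin{lemma}[Switches are spread out]\label{spread}
Let $P_{ij}\subset\Z^m$ be the set of positions of the $j$-switches in $w_i$. With probability at least $1-\ell^{O(1)}2^{-L}$, every nonzero linear map $\nu:\R^m\to\R$ takes at least $L$ distinct values on each $P_{ij}$.
\end{lemma}

\begin{proof}
First fix $i$, $j$ and $\nu$. Choose $n$ with $\nu(e_n)\ne0$, and resample the $n$-dials. By Lemma~\ref{plenty} we may assume that every stretch of $w_i$ contains a $j$-switch and at least $\ell^{4/5}$ $n$-dials; this condition is unaffected by the resampling.

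For $1\le q\le2L$, let $y_q$ be the value of $\nu$ at the position of the first $j$-switch in stretch $2q$. Given all dials outside stretch $2q-1$, the values $y_1,\dots,y_{q-1}$ are determined, while $y_q$ is a constant plus $2\nu(e_n)S_k$ with $k\ge\ell^{4/5}$. By \eqref{binomial}, the probability that $y_q$ repeats an earlier value, given those values, is at most $2L\ell^{-2/5}\le1/8$. If there are fewer than $L$ distinct values, then at least $L$ indices are repeats. This has probability at most $\binom{2L}{L}8^{-L}\le2^{-L}$.

Now let $\nu$ vary. The number of values of $\nu$ on $P_{ij}$ depends on $\nu$ only through the set of integer vectors in $[-2\ell,2\ell]^m$ that it kills. This set is determined by its linear span, which has a basis of fewer than $m$ such vectors. So it is enough to test a fixed list of at most $(4\ell+1)^{m^2}$ maps $\nu$, and a union bound finishes the proof.
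\end{proof}

The limit in the next statement appears in \cite[\S3]{CDDHS}, where it is drawn from results on other models of random matrices. We include a direct proof for reduced words.

\begin{proposition}[Torsion in the abelianization]\label{torsion}
If $r\le m-1$, then $R$ \aas has full rank, and
$$\Pr\bigl(\ab(\Gamma)\cong\Z^d\bigr)\longrightarrow\prod_{j=d+1}^m\frac1{\zeta(j)}.$$
\end{proposition}

\begin{proof}
The event in question is that $W$ has rank $r$ modulo every prime. Fix $p_0\ge2$, and consider first the primes $p>p_0$. Resample all dials. By Lemma~\ref{plenty} we may assume that each relator has at least $\ell^{4/5}$ dials of each kind. The entries of $W$ are now independent, and by \eqref{binomial} each lies in a given class modulo $p$ with probability at most $1/p+\ell^{-2/5}$.

Every minor of $W$ has absolute value at most $\ell^r$. Apply Lemma~\ref{sieve} to the first $r+1$ columns and the primes $p>\ell^{2/5}$, with $\epsilon=2\ell^{-2/5}$ and $D=r\log_2\ell$. It shows that \aas $W$ has rank $r$ modulo all these primes. In particular $R$ \aas has full rank.

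If $p_0<p\le\ell^{2/5}$, a row lies in a given subspace of $\mathbb F_p^m$ of codimension at least two with probability at most $(2/p)^2$. The span of the preceding rows is such a subspace. So the probability of a rank drop at any of these primes is at most $\sum_{p>p_0}4r/p^2\le4r/p_0$.

For the small primes, return to the unconditioned law of a relator $w$. We claim that $\mathbb E\,\xi(\A(w))\to0$ for every nontrivial character $\xi:\Z^m\to S^1$. Consider the blocks $a_1a_1xa_1$, where $x$ is any letter other than $a_1^{-1}$. If $\xi(\A(x))$ depends on $x$, resampling these blocks proves the claim, since their number tends to infinity in probability. Otherwise $\xi(e_j)=-1$ for all $j$. In that case $\xi(\A(w))=(-1)^{|w|}$, which has mean zero.

Thus $W$ is asymptotically uniform modulo $\prod_{p\le p_0}p$. The probability that it has rank $r$ modulo all $p\le p_0$ therefore tends to $\prod_{p\le p_0}\prod_{j=d+1}^m(1-p^{-j})$. Now let $p_0\to\infty$.
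\end{proof}

\section{The Alexander polynomial of a random group}\label{sec-alex}

\begin{theorem}[Trivial Alexander polynomial]\label{alex}
If $r\le m-2$, then
$$\Pr(R\text{ has full rank and }\Delta\ne1)\le\ell^{O(1)}2^{-L},\qquad L=\lfloor\ell^{1/10}\rfloor.$$
\end{theorem}

\begin{proof}
Suppose that $R$ has full rank, and let $f$ be a prime of $\Q[H]$. The field $\kappa(f)$ is generated by $z_1,\dots,z_m$ and has transcendence degree $d-1\ge1$ over $\Q$. So some $z_j$ is transcendental in $\kappa(f)$. Let $\cP$ be the set of primes $f$, up to units, for which $z_m$ is transcendental in $\kappa(f)$. The model is invariant under permutations of the generators. At the cost of a factor $m$, it therefore suffices to bound the probability that $R$ has full rank and some member of $\cP$ divides $\Delta$.

Resample all switches. This leaves $W$, $H$, $\cP$ and the positions of all blocks unchanged. We may thus assume that $R$ has full rank and that the conclusion of Lemma~\ref{spread} holds. We will apply Lemma~\ref{sieve} to the first $r+1$ columns of $J$. Since $r+1<m$, these do not include column $m$.

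\emph{Independence.} For $j<m$ we have
$$\partial_j(a_ja_ja_ma_j)-\partial_j(a_ja_ma_ja_j)=(1+z_j+z_j^2z_m)-(1+z_jz_m+z_j^2z_m)=z_j(1-z_m).$$
The two words have the same weight vector, and $\partial_n$ vanishes on both for $n\ne j,m$. So changing a $j$-switch in $w_i$ changes only the entries $J_{ij}$ and $J_{im}$. For $j<m$ we obtain
\begin{equation}\label{entry}
J_{ij}=C_{ij}+z_j(1-z_m)\sum_\sigma b_\sigma z^{x(\sigma)}.
\end{equation}
Here $C_{ij}$ is fixed by the conditioning, $\sigma$ runs over the $j$-switches of $w_i$, and $x(\sigma)$ is the position of $\sigma$. The $b_\sigma\in\{0,1\}$ are independent and uniform. Different entries involve different switches, so the entries outside column $m$ are independent.

\emph{Small probability of each residue.} Let $f\in\cP$. The $z_m$-adic valuation of $\Q(z_m)$ extends to a real-valued valuation $v$ of the finitely generated extension $\kappa(f)$. This valuation is trivial on $\Q^\times$. The homomorphism $x\mapsto v(z^x)$ extends to a linear map $\nu:\R^m\to\R$ with $\nu(e_m)=1$.

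By Lemma~\ref{spread}, there are $L$ switches in \eqref{entry} whose monomials $z^{x(\sigma)}$ have distinct valuations. These monomials are then linearly independent over $\Q$ in $\kappa(f)$. Moreover $z_j(1-z_m)\ne0$ in $\kappa(f)$. Whatever the other switches do, the $2^L$ settings of these $L$ switches give $2^L$ different values of $J_{ij}$ modulo $f$. Hence hypothesis (1) of Lemma~\ref{sieve} holds with $\epsilon=2^{-L}$.

\emph{Few prime factors.} By Cramer's rule there are independent homomorphisms $\phi_1,\dots,\phi_d:\Z^m\to\Z$ that kill the rows of $W$ and whose nonzero coefficients are, up to sign, $r\times r$ minors of $W$. These coefficients are at most $\ell^r$ in absolute value. Together the $\phi_n$ induce an injection $H\to\Z^d$. For $0\ne h\in\Q[H]$, put
$$\operatorname{width}(h)=\sum_{n=1}^d\Bigl(\max_{\operatorname{supp}h}\phi_n-\min_{\operatorname{supp}h}\phi_n\Bigr).$$
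Width is additive under products, since $\Q[H]$ is a domain. A prime is not a monomial, so its width is at least $1$. Every minor of $J$ is a combination of monomials $z^x$ with $\|x\|_1\le r\ell$, so a nonzero minor has width at most $2dr\ell^{r+1}$. Hence hypothesis (2) holds with $D=2dr\ell^{r+1}$.

By Lemma~\ref{sieve}, the conditional probability that $J$ drops rank modulo some $f\in\cP$ is at most $r(D+1)2^{-L}$.
\end{proof}

\section{Peaks and free kernels}\label{sec-peaks}

The method of this section is due to Sapir and \v Spakulov\'a \cite{SS}, building on Brown's criterion \cite{Br}. It was extended to several relators by the minimum and maximum conditions of \cite{KKW}. We need control at the top and bottom of all relators at once, so we give the argument in full.

A \emph{height function} for $R$ is a linear map $\chi:\R^m\to\R$ that vanishes on every $\A(w_i)$ and on no $e_j$. View $w_i$ as a labeled cycle with a base vertex, and give the vertex following a prefix $u$ the height $\chi(\A(u))$. We say that $w_i$ has a \emph{peak} if exactly one of its vertices is highest. The \emph{type} of the peak is the pair of indices of the generators labeling the two edges at that vertex.

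Call $R$ \emph{$\chi$-peaked} if the following holds for each of $\chi$ and $-\chi$: every relator has a peak, and the $r$ types are the edges of a forest on $\{1,\dots,m\}$. Loops and repeated edges are not allowed.

\begin{lemma}[Peaks give a free kernel]\label{free}
If $R$ is $\chi$-peaked for some height function $\chi$, then $\Gamma$ maps onto $\Z$ with free kernel. In particular, $K$ is free.
\end{lemma}

\begin{proof}
Being peaked is an open condition on $\chi$ within a rational subspace. We may therefore assume that $\chi$ induces a surjection $\Gamma\to\Z$. Let $Y$ be the corresponding cover of the presentation complex, with vertex set $\Z$. Let $Y[u,v]$ consist of the cells all of whose vertices lie in $[u,v]$.

To pass from $Y[u,v-1]$ to $Y[u,v]$, we add the vertex $v$, at most one edge for each generator, and at most one $2$-cell for each relator. The boundary of a new $2$-cell passes through $v$ exactly once. So it crosses exactly two new edges, once each, namely those given by its type. The types of the new $2$-cells form a forest, and a leaf of this forest is a free edge of a new $2$-cell. Removing leaves one at a time collapses all the new $2$-cells.

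Thus $Y[u,v]$ deformation retracts onto the union of $Y[u,v-1]$ with a vertex and some edges. Using $-\chi$, the same holds with $Y[u+1,v]$ in place of $Y[u,v-1]$. By induction, each $Y[u,v]$ is homotopy equivalent to a graph, and $\pi_1(Y[-n,n],0)$ is a free factor of the free group $\pi_1(Y[-n-1,n+1],0)$. Choosing nested bases shows that their union $\pi_1(Y,0)=\ker\chi$ is free. Finally, $K\le\ker\chi$.
\end{proof}

Now assume $r\le m-2$, and fix $k\ge1$. We will try $2k$ directions in a plane orthogonal to the weight vectors. Let $g=(g_1,g_2)$ be a pair of vectors in $\R^m$. If $\A(w_1),\dots,\A(w_r),g_1,g_2$ are linearly independent, let $u_1,u_2$ be the last two vectors in their Gram--Schmidt orthonormalization, and set
$$\chi_j(x)=\bigl\langle\cos(\pi j/k)\,u_1+\sin(\pi j/k)\,u_2,\ x\bigr\rangle\qquad(1\le j\le2k).$$
Note that $\chi_{j+k}=-\chi_j$. Call $(R,g)$ \emph{separated} if the $\chi_j$ are defined and are height functions, and in every relator
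\begin{enumerate}
\item the base vertex is not highest for any $\chi_j$;
\item a vertex that is highest for $\chi_j$ lies more than $2$ below the maximum of $\chi_{j'}$, for every $j'\ne j$.
\end{enumerate}

\begin{lemma}[Different directions have different maxima]\label{separated}
If $g_1,g_2$ are independent standard Gaussian vectors, independent of $R$, then $(R,g)$ is \aas separated.
\end{lemma}

\begin{proof}
Interpolate the $r$ walks linearly, parametrize them by $[0,1]$, and divide by $\sqrt\ell$. By the invariance principle for non-backtracking walk \cite{FH}, they converge in law, in the uniform topology, to independent Brownian motions whose covariance is a positive multiple of the identity.

For any continuous paths $B_1,\dots,B_r$ starting at $0$, define the $\chi_j$ from the endpoints $B_i(1)$ and $g$ as above. They are unchanged by rescaling the paths. Put $h_{ij}(t)=\max(\chi_j\circ B_i)-\chi_j(B_i(t))$, and let $\eta$ be the least of the numbers
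$$|\chi_j(e_n)|,\qquad h_{ij}(0),\qquad \min_t\bigl(h_{ij}(t)+h_{ij'}(t)\bigr)\quad(j\ne j').$$
Set $\eta=0$ if the $\chi_j$ are undefined. The function $\eta$ is continuous on the open set where they are defined. If the rescaled walks have $\eta>2/\sqrt\ell$, then $(R,g)$ is separated. It is therefore enough to prove that $\eta>0$ almost surely in the Brownian limit.

In the limit, the $r+2\le m$ vectors $B_i(1),g_1,g_2$ are independent isotropic Gaussians. So the frame $(u_1,u_2)$ is almost surely defined, and its law is rotation-invariant. In particular $\chi_j(e_n)\ne0$ almost surely. The bridge $B_i(t)-tB_i(1)$ is independent of the frame, and has the same projection as $B_i$ to the plane of $u_1,u_2$. Given the frame, this projection is thus a planar Brownian bridge, and so $h_{ij}(0)>0$ almost surely.

Almost surely, the convex hull of a planar Brownian bridge has nonempty interior and $C^1$ boundary; see \cite{CHM} for Brownian motion and \cite[\S3.2]{SS} for the bridge. No point of such a hull maximizes two different unit linear functionals. Hence $h_{ij}$ and $h_{ij'}$ have no common zero, and their sum has a positive minimum.
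\end{proof}

\begin{proposition}[Random groups are free-by-cyclic]\label{peaks}
If $r\le m-2$, then \aas $R$ is $\chi$-peaked for some height function $\chi$. Hence \aas $\Gamma$ maps onto $\Z$ with free kernel, and $K$ is free.
\end{proposition}

\begin{proof}
Fix $k$, $g$, and the lengths $\ell_1,\dots,\ell_r$ of the relators. Call a tuple $R$ with these lengths \emph{bad} if $(R,g)$ is separated but $R$ is not $\chi_j$-peaked for any $j$. Given a bad tuple $R$ and $1\le j\le k$, we build a tuple $R^{(j)}$ with lengths $\ell_i+8$.

For each $\psi\in\{\chi_j,-\chi_j\}$ and each $n$, let $x_n$ be the one of $a_n^{\pm1}$ that increases $\psi$. At the first $\psi$-highest vertex of $w_i$, insert the commutator
$$x_ix_mx_i^{-1}x_m^{-1}.$$
That vertex is not the base vertex. The letter before it increases $\psi$ and the letter after it decreases $\psi$, so the new word is reduced. The weight vectors are unchanged, and therefore so are $\chi_1,\dots,\chi_{2k}$.

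Each inserted vertex lies within Euclidean distance $\sqrt2$ of the vertex where the insertion was made. By separation, it is strictly below the maximum for each of the $2k-1$ directions other than $\psi$. It follows that the new $i$th relator has a $\psi$-peak in the middle of the commutator inserted for $\psi$, and that this peak has type $\{i,m\}$. These types form a star, so $R^{(j)}$ is $\chi_j$-peaked. It also follows that for directions other than $\pm\chi_j$, the highest vertices and their adjacent letters have not changed. So $R^{(j)}$ is not $\chi_{j'}$-peaked for any other $j'\le k$.

We can therefore recover $j$ from $R^{(j)}$, and then recover $R$ by deleting the four letters around each of the two peaks in each relator. Thus $(R,j)\mapsto R^{(j)}$ is injective. Increasing the length by $8$ multiplies the number of reduced words by $(2m-1)^8$. Hence the proportion of bad tuples is at most $(2m-1)^{8r}/k$.

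Average over the lengths and over Gaussian $g$. By Lemma~\ref{separated}, the probability that $R$ is peaked for no height function is at most $(2m-1)^{8r}/k+o(1)$. Since $k$ is arbitrary, this probability tends to zero. The remaining claims follow from Lemma~\ref{free}.
\end{proof}

\section{Residual nilpotence and its consequences}\label{sec-main}

Throughout this section $r\le m-2$.

\begin{proof}[Proof of the first part of Theorem~\ref{main}]
Asymptotically almost surely, $R$ has full rank (Proposition~\ref{torsion}), $\Delta=1$ (Theorem~\ref{alex}), and $K$ is free (Proposition~\ref{peaks}). Proposition~\ref{criterion} then embeds $\Gamma$ in $\widehat\Gamma\cong\widehat F_d$ for every $p\nmid|T|$. Such primes exist because $T$ is finite, and every subgroup of $\widehat F_d$ is residually torsion-free nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{parafree}]
We may assume that $R$ has full rank, that $\Gamma$ is residually nilpotent, and that $\Gamma$ is not free (Remark~\ref{models}). We claim that $\Gamma$ is then parafree exactly when $T=0$. The theorem follows from this and Proposition~\ref{torsion}.

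A parafree group has torsion-free abelianization. Conversely, suppose $T=0$, and choose a homomorphism $F_d\to\Gamma$ inducing an isomorphism of abelianizations. A subset of a nilpotent group generates it as soon as it generates the abelianization, so $N_{s,d}\to\Gamma/\Gamma_{s+1}$ is onto for each $s$. For any prime $p$, the induced map $\widehat F_d\to\widehat\Gamma$ is a surjection between free pro-$p$ groups of rank $d$, and hence an isomorphism. So the embedding $N_{s,d}\to\widehat N_{s,d}$ factors through $\Gamma/\Gamma_{s+1}$. Thus $N_{s,d}\to\Gamma/\Gamma_{s+1}$ is also injective.
\end{proof}

Here are the first four decimal places of some of the limiting probabilities.
$$\begin{array}{c|ccccc}
\Pr(\text{parafree}) & m=3 & m=4 & m=5 & m=6 & m\to\infty\\
\hline
r=1 & .8319 & .9239 & .9643 & .9829 & 1\\
r=m-2 & .8319 & .7686 & .7412 & .7286 & .7167
\end{array}$$

Recall that a group is \emph{RFRS} if it has a chain $U_0\ge U_1\ge\cdots$ of finite-index normal subgroups, starting with the whole group and with trivial intersection, such that each map $U_n\to U_n/U_{n+1}$ factors through a free abelian group.

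\begin{corollary}[No passage to finite index is needed]
Asymptotically almost surely, $\Gamma$ is residually a finite $p$-group for every prime $p$, is bi-orderable, and is RFRS.
\end{corollary}

\begin{proof}
Finitely generated torsion-free nilpotent groups are residually $p$ for all $p$ \cite{Gr} and are bi-orderable. Both properties pass to subgroups of direct products.

For the last property, embed $\Gamma$ in $\widehat F_d$ and let $U_n=\Gamma\cap\Phi_n$, where $\Phi_0\ge\Phi_1\ge\cdots$ is the Frattini series of $\widehat F_d$. Each $\Phi_n$ is free pro-$p$, so its topological abelianization is torsion-free. The image of $U_n$ in that abelianization is a finitely generated free abelian group through which $U_n\to U_n/U_{n+1}$ factors.
\end{proof}

Magnus \cite{Ma} studied the problem of finding, for a given $w\in F_m$, all $u$ with $w\in\nc u$. The embedding solves this problem for almost all $w$ when $m\ge3$.

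\begin{corollary}[Proper quotients lose deficiency]
Asymptotically almost surely, no proper quotient of $\Gamma$ has a finite presentation of deficiency at least $d$. In particular, a random word $w\in F_m$ with $m\ge3$ \aas lies in $\nc u$ only when $u$ is conjugate to $w^{\pm1}$.
\end{corollary}

\begin{proof}
Assume that $R$ has full rank, and fix $p\nmid|T|$ with $\Gamma\hookrightarrow\widehat\Gamma$. Let $Q$ be a quotient of $\Gamma$ with a presentation of deficiency at least $d$. Since $\dim H_1(Q;\mathbb F_p)\le d$, the deficiency is exactly $d$ and the weight vectors of the relators of $Q$ are independent modulo $p$. Hence $\widehat Q\cong\widehat F_d$, and the surjection $\widehat\Gamma\to\widehat Q$ is an isomorphism. So $\Gamma\to Q$ is injective.

For $r=1$, this shows that $w\in\nc u$ implies $\nc w=\nc u$. By a theorem of Magnus \cite{Ma}, $u$ is then conjugate to $w^{\pm1}$.
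\end{proof}

\section{Sharpness and the distribution of steps}\label{sec-sharp}

\begin{proof}[Proof of the second part of Theorem~\ref{main}]
Let $r\ge m-1$. Apply Proposition~\ref{torsion} to the first $m-1$ relators. It shows that $\ab(\Gamma)$ \aas has torsion-free rank at most one, and that $\ab(\Gamma)$ is cyclic with probability at least $1/(\zeta(2)\cdots\zeta(m))-o(1)$.

Let $G$ be a nilpotent quotient of $\Gamma$. In the first event, $G_2/G_3$ is a quotient of the finite group $\bigwedge^2\ab(\Gamma)$. All later lower central quotients are then finite, and so is $G_2$. Thus $G$ is abelian if it is torsion-free. In the second event, $G$ is cyclic. Since $\Gamma$ is \aas nonabelian, both assertions follow.
\end{proof}

The distribution of the step of a random nilpotent group was left for future work in \cite[\S6]{CDDHS}. For $r<m$, which is the range in which these groups are always infinite, only the extreme values occur. The case $r\le m-2$ below also follows from \cite{GMO}, and the probability of step one is computed in \cite{CDDHS}.

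\begin{proposition}[Distribution of steps]
If $r\le m-2$, then \aas $N_{s,m}/\nc R$ has step $s$ for all $s$. If $r=m-1$, then \aas one of the following holds:
\begin{enumerate}
\item $N_{s,m}/\nc R\cong\Z$ for all $s$;
\item $N_{s,m}/\nc R$ has step $s$ for all $s$.
\end{enumerate}
The first alternative has limiting probability $1/(\zeta(2)\cdots\zeta(m))$.
\end{proposition}

\begin{proof}
Assume that $R$ has full rank. If $d\ge2$, then some pro-$p$ completion of $\Gamma$ is free of rank $d$, so the lower central series of $\Gamma$ cannot stabilize.

Let $d=1$. If $T=0$, then every nilpotent quotient of $\Gamma$ is cyclic and (1) holds. By Proposition~\ref{torsion}, it remains to show that $\Gamma_j=\Gamma_{j+1}$ for some $j\ge2$ forces $T=0$.

Put $G=\Gamma/\Gamma_j$. Full rank implies that the presentation complex has no second homology, so $H_2(\Gamma)=0$. The exact sequence $H_2(\Gamma)\to H_2(G)\to\Gamma_j/\Gamma_{j+1}$ then gives $H_2(G)=0$. As in the previous proof $G_2$ is finite, so $G=P\rtimes\langle t\rangle$ with $P$ finite and $t$ of infinite order. The Wang sequence
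$$H_2(G)\longrightarrow H_1(P)\xrightarrow{\ t-1\ }H_1(P)\longrightarrow H_1(G)\longrightarrow\Z\longrightarrow0$$
shows that $t-1$ is injective on the finite group $H_1(P)$, and hence surjective. Therefore $\ab(\Gamma)=H_1(G)\cong\Z$.
\end{proof}

One question remains open. For $r\ge m-1$, we do not know whether the probability that $\Gamma$ is residually nilpotent, with torsion allowed in the quotients, tends to zero.

\end{document}
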